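\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\CH}{\mathbb{CH}}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ent}{Ent}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Volume comparison on K\"ahler manifolds]{Volume comparison and the bottom of the $p$-spectrum on K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
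We prove a Bishop volume comparison theorem, with complex hyperbolic space as the model, for complete K\"ahler manifolds whose Ricci curvature has a negative lower bound. We deduce the sharp upper bound for the volume entropy and show that, among compact manifolds, only ball quotients attain it. This answers a question of Ledrappier and Wang. We also obtain the sharp upper bound for the bottom of the spectrum of the $p$-Laplacian for every $p$.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,J,g)$ be a complete connected K\"ahler manifold of complex dimension $m\ge2$. Fix $o\in M$ and let $r$ be the distance from $o$. The volume entropy of $M$ is
\[
\Ent(M)=\limsup_{R\to\infty}\frac{\log\vol B(o,R)}{R}.
\]
For noncompact $M$, the bottom of the spectrum of the $p$-Laplacian is
\[
\lambda_{1,p}(M)=\inf\left\{\frac{\int_M|\nabla\varphi|^p}{\int_M|\varphi|^p}\ :\ \varphi\in C_c^\infty(M)\setminus\{0\}\right\}.
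\]
The test functions $e^{-kr/p}$ with $k>\Ent(M)$ show that
\begin{equation}\label{brooks}
\lambda_{1,p}(M)\le\big(\Ent(M)/p\big)^p .
\end{equation}
The complex hyperbolic space $\CH^m$ of holomorphic sectional curvature $-4$ has $\Ric=-2(m+1)g$, $\Ent=2m$ and $\lambda_{1,p}=(2m/p)^p$. Its balls have volume
\[
V(R)=\frac{\pi^m}{m!}\sinh^{2m}R .
\]

If $\Ric\ge-2(m+1)g$, Bishop's theorem compares $M$ with a real hyperbolic space, which is not K\"ahler, and gives only $\Ent(M)^2\le4m^2+2m-2$. Li and Wang \cite{li-wang} proved Laplacian and volume comparison with $\CH^m$ under the stronger assumption of a lower bound on the bisectional curvature. Under that assumption Ledrappier and Wang \cite{ledrappier-wang} characterized compact ball quotients by the equality $\Ent=2m$ on the universal cover. They asked \cite[\S4]{ledrappier-wang} whether the entropy bound and its rigidity hold under the Ricci bound alone. The usual proof is not available, since Liu \cite{liu-local} showed that the pointwise Laplacian comparison then fails. We show that the volume comparison holds nevertheless.

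\begin{theorem}\label{main}
Let $M$ be a complete K\"ahler manifold of complex dimension $m\ge2$ with $\Ric\ge-2(m+1)g$. Then for every $o\in M$ and every $R>0$,
\[
\vol B(o,R)\le\frac{\pi^m}{m!}\sinh^{2m}R .
\]
Equality holds if and only if $B(o,R)$ is holomorphically isometric to a ball of radius $R$ in $\CH^m$.
\end{theorem}

\begin{theorem}\label{entropy}
Let $M$ be as in Theorem \ref{main}. Then $\Ent(M)\le2m$. If $M$ is the universal cover of a compact K\"ahler manifold, then equality holds if and only if $M$ is isometric to $\CH^m$.
\end{theorem}

By \eqref{brooks}, Theorem \ref{entropy} has the following consequence.

\begin{corollary}\label{spectrum}
Let $M$ be as in Theorem \ref{main} and noncompact. Then for every $1<p<\infty$,
\[
\lambda_{1,p}(M)\le\left(\frac{2m}{p}\right)^p .
\]
If $M$ is the universal cover of a compact K\"ahler manifold and equality holds for one value of $p$, then $M$ is isometric to $\CH^m$.
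\end{corollary}

For $p=2$, Corollary \ref{spectrum} is due to Munteanu \cite{munteanu-sharp,munteanu-rigid}, and we use his rigidity theorem for the equality case of Theorem \ref{entropy}. Munteanu and Wang \cite{munteanu-wang} extended the inequality to $p\le2m+4$. For volumes under a Ricci bound, Liu proved the sharp comparison for sufficiently small balls in real analytic metrics \cite{liu-local}, and a non-sharp improvement of the Riemannian comparison in general \cite{liu-ricci}. See \cite{ni-zheng} for comparison under other curvature conditions, and \cite{zhang,datar-seshadri} for the total volume in positive curvature.

The proof of Theorem \ref{main} uses the K\"ahler condition through one identity, the formula for the divergence of $J^*\Hess u(\nabla u,\cdot)$. It was used for the Laplacian by Guedj, Kolev and Yeganefar \cite{gky}, and with the weight $|\nabla u|^{p-2}$ by Blacker and Seto \cite{blacker-seto}. Equivalent integrations by parts underlie \cite{munteanu-sharp,munteanu-wang}. A weight that depends on $|\nabla u|$ creates the cross term
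\[
\langle\Hess u(\nabla u,\cdot),J^*\Hess u(\nabla u,\cdot)\rangle ,
\]
which Blacker and Seto single out as the obstacle for $p>2$. For the weight $|\nabla u|^{p-2}$ its coefficient grows with $p$, and volume comparison corresponds to $p=\infty$.

We deal with this term by giving different weights to the Bochner formula and to the K\"ahler identity. We also replace $r$ by the solution $u$ of a semilinear equation, chosen so that the unknown components of $\Hess u$ complete to a square. In the limit the equation imposes the constraint $|\nabla u|\le1$, in the manner of Evans \cite{evans}. Hence $u\le r$, and it suffices to bound the volume of $\{u<R\}$. The gradient is allowed to drop below $1$ where $\Delta u$ is smaller than in the model, which smooths out the cut locus.

Section \ref{sec:div} contains the divergence formula, and Section \ref{sec:pde} the construction of $u$. Theorems \ref{main} and \ref{entropy} are proved in Sections \ref{sec:vol} and \ref{sec:ent}.

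\section{Divergence formula}\label{sec:div}

Throughout, $\kappa=2(m+1)$ and $\Ric\ge-\kappa g$. For $t>0$ set
\[
C=\coth t,\qquad T=\tanh t,\qquad A=V',\qquad H=A'/A=(2m-1)C+T .
\]
When a positive function $u$ is given, functions of $t$ are evaluated at $t=u$. For a symmetric $2$-tensor $S$ we write $J^*S=S(J\cdot,J\cdot)$, and we identify $1$-forms with vector fields.

\begin{definition}
Let $u>0$ belong to $W^{3,p}_{\rm loc}$ for all $p<\infty$. Put $Q=|\nabla u|^2$ and
\begin{gather*}
\Sigma=\Hess u-C\,(Qg-\nabla u\otimes\nabla u)-T\,J\nabla u\otimes J\nabla u,\qquad s=\tr\Sigma=\Delta u-HQ,\\
X_1=s\nabla u-\Sigma(\nabla u,\cdot),\qquad X_2=J^*\Sigma(\nabla u,\cdot).
\end{gather*}
For a vector field $Y$ let $\cD Y=A\diver(Y/A)=\diver Y-H\langle Y,\nabla u\rangle$.
\end{definition}

The tensor $\Sigma$ vanishes for the distance function of $\CH^m$. Where $Q>0$, let $\nu=\nabla u/|\nabla u|$ and write
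\[
\Sigma(\nu,\cdot)=c_1\nu+c_3J\nu+\xi,\qquad J^*\Sigma(\nu,\cdot)=c_2\nu-c_3J\nu+\zeta,\qquad \xi,\zeta\perp\nu,J\nu .
\]
Let $\Sigma^\perp$ be the restriction of $\Sigma$ to $\{\nu,J\nu\}^\perp$. Since $\nabla Q=2\Sigma(\nabla u,\cdot)$, we have $\langle\nabla Q,\nabla u\rangle=2Qc_1$ and
\begin{equation}\label{components}
\begin{aligned}
|\Sigma|^2&=c_1^2+c_2^2+2c_3^2+2|\xi|^2+2|\zeta|^2+|\Sigma^\perp|^2,\\
\langle\Sigma,J^*\Sigma\rangle&=2c_1c_2-2c_3^2+4\langle\xi,\zeta\rangle+\langle\Sigma^\perp,J^*\Sigma^\perp\rangle,\\
\langle X_1,\nabla u\rangle&=Q(s-c_1),\qquad \langle X_1,\nabla Q\rangle=2Q(sc_1-c_1^2-c_3^2-|\xi|^2),\\
\langle X_2,\nabla u\rangle&=Qc_2,\qquad\qquad\ \langle X_2,\nabla Q\rangle=2Q(c_1c_2-c_3^2+\langle\xi,\zeta\rangle).
\end{aligned}
\end{equation}

\begin{lemma}\label{basic}
Almost everywhere on $\{Q>0\}$ we have $\cD\nabla u=s$ and
\begin{align*}
\cD X_1&=s^2-|\Sigma|^2-Q\big[2Cs+(H-2C)c_1+2Tc_2\big]-\kappa Q^2-\Ric(\nabla u,\nabla u),\\
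\cD X_2&=\langle\Sigma,J^*\Sigma\rangle+Q\big[(C-T)s-2Cc_1-(H+2C)c_2\big]-\kappa Q^2-\Ric(\nabla u,\nabla u).
\end{align*}
\end{lemma}

\begin{proof}
Write $S=\Hess u$. Since $X_1=s\nabla u-\frac12\nabla Q$ and $\Delta u=s+HQ$, the Bochner formula gives
\[
\cD X_1=s^2-|S|^2-H'Q^2-HQc_1-\Ric(\nabla u,\nabla u).
\]
The formula for $\cD X_1$ follows from $H'=2m-(2m-1)C^2-T^2$ and
\[
|S|^2=|\Sigma|^2+2Q\big[C(s-c_1)+Tc_2\big]+Q^2\big[(2m-1)C^2+T^2+2\big].
\]

The $(1,1)$-form associated with $S+J^*S$ is closed, so $\diver(S+J^*S)=d\Delta u$. Also $\diver S=d\Delta u+\Ric(\nabla u,\cdot)$. This gives the identity of \cite{gky} and \cite[\S3]{blacker-seto},
\[
\diver\big(J^*S(\nabla u,\cdot)\big)=\langle S,J^*S\rangle-\Ric(\nabla u,\nabla u).
\]
As $X_2=J^*S(\nabla u,\cdot)-(C+T)Q\nabla u$, we get
\begin{align*}
\cD X_2={}&\langle S,J^*S\rangle-\Ric(\nabla u,\nabla u)-HQ\big[c_2+(C+T)Q\big]\\
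&-(C+T)Q(s+2c_1)-(2-C^2-T^2)Q^2 .
\end{align*}
It remains to substitute
\[
\langle S,J^*S\rangle=\langle\Sigma,J^*\Sigma\rangle+2Q\big[C(s-c_2)+Tc_1\big]+(2m-2)C^2Q^2 .\qedhere
\]
\end{proof}

We will multiply each of the three vector fields by a function of $u$ and a function of $Q$. The functions of $u$ are chosen to cancel the terms linear in $s$ and $c_2$ at the model. Fix $R>0$, let $E(t)=V(R)-V(t)$, and let $a,b$ solve the linear system
\begin{equation}\label{ode}
a'=2Ca+(C-T)b-E,\qquad b'=(H+2C)b-2Ta,\qquad a(R)=b(R)=0
\end{equation}
on $(0,R]$. Put
\[
\theta=b/a,\qquad \ell=2a/E,\qquad \gamma=\ell A/E .
\]
As $t\uparrow R$ we have $E\sim A(R)(R-t)$, $a\sim\frac12A(R)(R-t)^2$ and $b=O((R-t)^3)$. Hence $\ell\sim R-t$, $\gamma\to1$ and $\theta\to0$. Where $a>0$, \eqref{ode} gives
\begin{equation}\label{logder}
\frac{\ell'}{\ell}=2C+(C-T)\theta-\frac{2-\gamma}{\ell},\qquad
\theta'=\theta\Big(H+\frac2\ell-(C-T)\theta\Big)-2T .
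\end{equation}

\begin{lemma}\label{weights}
On $(0,R)$ we have $a>0$, $0\le\theta\le\frac1{m+1}$ and $\frac12\ell(C+1)+\gamma\le1$.
\end{lemma}

\begin{proof}
Let $(t_0,R)$ be the maximal interval on which $a>0$. There $b\ge0$, by the second equation in \eqref{ode}. Let $x=\frac12\ell(C+1)$. By \eqref{logder} and $H+2C\ge\frac32(C+1)$,
\[
\frac{x'}{x}=1-C+\frac{\ell'}\ell\ge\frac{2x+\gamma-2}{\ell},\qquad
\frac{\gamma'}\gamma=H+\frac\gamma\ell+\frac{\ell'}\ell\ge\frac{3x+2\gamma-2}{\ell}.
\]
So $\Phi=x+\gamma$ satisfies $\Phi'\ge2\Phi(\Phi-1)/\ell$. Since $\Phi\to1$ as $t\uparrow R$, it follows that $\Phi\le1$ on $(t_0,R)$.

In particular $2/\ell\ge C+1$. At a point where $\theta=\frac1{m+1}$, we therefore have $\theta'\ge\frac{(2m-1)C+2T+1}{m+1}-2T>0$. Since $\theta\to0$ as $t\uparrow R$, there is no such point.

Finally, suppose $t_0>0$. Then $a(t_0)=b(t_0)=0$, so $a'(t_0)=-E(t_0)<0$. This contradicts $a>0$ on $(t_0,R)$.
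\end{proof}

It is convenient to set
\[
x_2=\tfrac12\ell(C-T),\qquad x_3=\tfrac12\ell(1+T),\qquad x_1=1-x_2-x_3 .
\]
By Lemma \ref{weights} these numbers are nonnegative, and $\ell\le\frac{2T}{1+T}\le\frac{1+T}2$. Hence
\begin{equation}\label{simplex}
\theta\le\tfrac13,\quad \gamma\le x_1,\quad \ell T\le x_3,\quad \ell^2\le x_3,\quad \ell H\le(4m-2)x_2+2mx_3\le4m-2 .
\end{equation}

The functions of $Q$ are defined through a parameter $z\in[0,\frac32]$. Let $0\le\eps\le\frac12$ and $\alpha=\frac{2}{(m-1)(m+3)}\le\frac25$, and put
\begin{gather*}
\tau=\max(1-z,0),\qquad w=1-\tau^2,\qquad v=w/z,\qquad y=1-\tfrac14(z-1)^2-\tfrac16\tau^3,\\
N=\alpha\tau^2+\eps,\qquad Q(z)=\exp\int_1^z N(z')\,\frac{dz'}{z'},\qquad Q(0)=0 .
\end{gather*}
Thus $v=1+\tau$ and $z\le Q\le1$ for $z\le1$, while $v=1/z$ and $Q=z^\eps$ for $z\ge1$. If $\eps>0$, then $Q(z)$ is an increasing bijection onto $[0,Q_*]$, where $Q_*=(3/2)^\eps$. Its inverse is Lipschitz, since $dz/dQ=z/(QN)$. So whenever $|\nabla u|^2\le Q_*$, the relation $Q(z)=|\nabla u|^2$ defines $z$, and hence $\tau,w,v,y,N$, as functions on the manifold.

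For $0<t<R$ define
\begin{equation}\label{sigma}
\begin{aligned}
\sigma(t,z)=z-1-\tau^2&+\tfrac12QN\big[\ell H-2+\theta\ell(C-T)-2\theta\ell Cv\big]\\
&+\theta\ell TQ(Nv+2\tau)(v-1).
\end{aligned}
\end{equation}
By \eqref{simplex}, there is a constant $K_m$ depending only on $m$ such that
\begin{equation}\label{sigmabound}
|\sigma-(z-1-\tau^2)|\le K_mQ(\tau^2+\eps).
\end{equation}
Our vector field is
\[
Y=az\,X_1-bw\,X_2+Ey\,\nabla u .
\]

\begin{lemma}[Divergence formula]\label{divergence}
Let $\eps>0$. Suppose that $0<u<R$, $|\nabla u|^2\le Q_*$ and
\begin{equation}\label{equation}
\Delta u=HQ+\sigma/\ell
\end{equation}
on an open set. Then $\cD Y+A\le a\ell^{-2}P$ almost everywhere on that set, where
\begin{align*}
P(t,z)={}&z\sigma^2+2\sigma\big[y-Qz+\theta x_2Q(z-w)\big]+2\gamma(1-Qy)\\
&+\kappa\ell^2(z-\theta w)Q(1-Q)+\ell^2T^2Q^2z(v-1)^2 .
\end{align*}
\end{lemma}

\begin{proof}
On $\{Q=0\}$ we have $\Delta u=-2/\ell\ne0$, while $\Hess u=0$ almost everywhere on this set. So it has measure zero.

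Elsewhere we expand $\cD Y$ using Lemma \ref{basic}, \eqref{components}, \eqref{ode} and
\[
Q\frac{dz}{dQ}=\frac zN,\qquad \frac{dw}{dz}=2\tau,\qquad -2\frac{dy}{dz}=z-1-\tau^2 .
\]
The result is
\begin{equation}\label{expansion}
\begin{aligned}
\cD Y={}&-a\mathcal B(c_1,c_2)-a\mathcal R+L_1c_1+L_2c_2\\
&+azs^2+s\big[E(y-Qz)+(C-T)bQ(z-w)\big]-AyQ\\
&-a(z-\theta w)\big(\kappa Q^2+\Ric(\nabla u,\nabla u)\big),
\end{aligned}
\end{equation}
where
\begin{align*}
\mathcal B(c_1,c_2)&=\frac zN\Big[(N+2)c_1^2+2\theta(Nv+2\tau)c_1c_2+Nc_2^2\Big],\\
\mathcal R&=\frac{2z}N\Big[(N+1)|\xi|^2+2\theta(Nv+\tau)\langle\xi,\zeta\rangle+N|\zeta|^2\Big]\\
&\quad+\frac{2z}N\Big[N(1-\theta v)+1-2\theta\tau\Big]c_3^2+z\Big[|\Sigma^\perp|^2+\theta v\langle\Sigma^\perp,J^*\Sigma^\perp\rangle\Big],\\
L_1&=\frac{2z}N\Big(as+E\frac{dy}{dz}\Big)-Qz\big[Ha+(C-T)b-E\big]+2QCbw,\\
L_2&=2QTa(w-z).
\end{align*}

The forms $\mathcal B$ and $\mathcal R$ are nonnegative. Indeed, $v\le2$, $\theta\le\frac1{m+1}$ and $((m+1)^2-4)N\ge2\tau^2$ imply $\theta^2(Nv^2+2\tau^2)\le N$. By the Cauchy--Schwarz inequality,
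\begin{align*}
\theta^2(Nv+2\tau)^2&\le\theta^2(N+2)(Nv^2+2\tau^2)\le(N+2)N,\\
\theta^2(Nv+\tau)^2&\le\theta^2(N+1)(Nv^2+\tau^2)\le(N+1)N .
\end{align*}
This settles $\mathcal B$ and the first bracket in $\mathcal R$. The other two brackets are nonnegative because $\theta v\le\frac23$ and $2\theta\tau\le\frac23$.

Now let $c_0=QT(v-1)$, so that $L_2=2azc_0$. Since $s=\sigma/\ell$ and $E=2a/\ell$, the definition \eqref{sigma} says precisely that $L_1=\frac{2az}N\theta(Nv+2\tau)c_0$. Therefore
\[
-a\mathcal B(c_1,c_2)+L_1c_1+L_2c_2=-a\mathcal B(c_1,c_2-c_0)+azc_0^2\le azc_0^2 .
\]
The last line of \eqref{expansion} is at most $a\kappa(z-\theta w)Q(1-Q)$. Substituting $A=2\gamma a/\ell^2$ gives the lemma.
\end{proof}

It remains to determine the sign of $P$, which is an explicit function of $(t,z)$.

\begin{lemma}\label{sign}
As $\eps\to0$, we have $P\le-\tau^3/15+o(1)$ uniformly on $(0,R)\times[0,\frac32]$.
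\end{lemma}

\begin{proof}
The function $Q(z)$ is $z^\eps$ times its value for $\eps=0$, and the latter tends to $0$ as $z\to0$. So $Q$ and $N$ converge uniformly as $\eps\to0$. By \eqref{simplex}, so do $\sigma$ and $P$. It is therefore enough to prove $P\le-\tau^3/15$ for $\eps=0$.

\emph{Case $z\ge1$.} Here $Q=w=1$, $\sigma=z-1\in[0,\frac12]$ and $y=1-\sigma^2/4$. By \eqref{simplex} and $1/z\ge2/3$,
\[
P=\sigma^2\Big[-1+\frac\sigma2+\frac\gamma2+2\theta x_2+\frac{\ell^2T^2}z\Big]
\le\sigma^2\Big[-1+\frac\sigma2+\frac1z\Big]=\frac{\sigma^3(\sigma-1)}{2z}\le0 .
\]

\emph{Case $z<1$.} Here $z=1-\tau$, $w=z(1+\tau)$ and $-\log Q=\alpha\int_0^\tau\frac{x^2}{1-x}\,dx$. The integrand is at most $x^2/z$, and also at most $3x^2/(1-x^3)$. Hence
\begin{equation}\label{Qbounds}
z(1-Q)\le\tfrac13\alpha\tau^3\le\tfrac2{15}\tau^3,\qquad 1-Q\le\tau^3 .
\end{equation}
By \eqref{sigma}, $\sigma=-\tau(1+j\tau)$, where $j=1-Qk$ and
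\[
k=\frac\alpha2(\ell H-2)+2\theta\ell T+\frac{\alpha\theta\ell}2\big[C-T-2C(1+\tau)+2T\tau(1+\tau)\big].
\]
The last bracket lies in $[-4C,0]$, because $C\ge T$. Using $H\ge4\theta C$, $\alpha(m-1)\le\frac25$ and \eqref{simplex}, we find $-\frac25\le k\le\frac45x_2+\frac{16}{15}x_3$. Thus
\begin{equation}\label{jbounds}
x_1-\tfrac1{15}x_3\le j\le\tfrac75 .
\end{equation}
We split $P/\tau^2$ into four parts.

(i) Direct expansion gives
\[
\frac{z\sigma^2+2\sigma(y-z)}{\tau^2}=-1-\frac\tau2+\frac{\tau^2}3-\tau^2jF,\qquad F=\frac32-\frac\tau3-jz .
\]
If $j\ge0$, then $F\ge\frac76\tau$, because $j\le\frac32$. If $j<0$, then $0<F\le\frac53$. In both cases \eqref{jbounds} gives $jF\ge\frac76\tau x_1-\frac19x_3$.

(ii) Since $z-w=-z\tau$ and $(1+j\tau)z\le\frac98$, we have $2\sigma\theta x_2Q(z-w)/\tau^2\le\frac34x_2$.

(iii) By \eqref{jbounds}, $1+j\tau\ge x_1(1+\tau)$. Also
\[
y-\tau z(1+\tau)=z-\tfrac14\tau^2+\tfrac56\tau^3\le z+\tfrac7{12}\tau^3 .
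\]
Writing $1-Qy=1-y+y(1-Q)$ and using $\gamma\le x_1$ and \eqref{Qbounds}, we get
\begin{align*}
\frac{2\sigma z(1-Q)+2\gamma(1-Qy)}{\tau^2}
&\le\frac{2x_1}{\tau^2}\Big[1-y+\big(z+\tfrac7{12}\tau^3\big)(1-Q)\Big]\\
&\le x_1\Big(\frac12+\frac35\tau+\frac76\tau^4\Big).
\end{align*}

(iv) Since $\kappa\alpha/3\le\frac45$, the last two terms of $P$ contribute at most $x_3(\frac45\tau+z)$ to $P/\tau^2$.

Adding the four parts and using $x_1+x_2+x_3=1$, we obtain
\[
\frac P{\tau^2}\le x_1\Big(-\frac12+\frac\tau{10}+\frac{\tau^2}3\Big)+x_2\Big(-\frac14-\frac\tau2+\frac{\tau^2}3\Big)+x_3\Big(-\frac{7\tau}{10}+\frac{4\tau^2}9\Big).
\]
Each of the three polynomials is at most $-\tau/15$ on $[0,1]$.
\end{proof}

\section{A modified distance function}\label{sec:pde}

We now solve \eqref{equation}. A complete manifold with Ricci curvature bounded below carries a smooth proper positive function with bounded gradient and bounded Laplacian \cite[Chapter I, Theorem 4.2]{schoen-yau}. Changing it on a compact set, we obtain a proper function $f$, smooth away from $o$, with $f=r$ on a small ball $\overline B(o,r_0)$ and $f>r_0$ outside it. Both $|\nabla f|$ and $\Delta f-(2m-1)|\nabla f|^2/f$ are bounded on $M\setminus\{o\}$.

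By \eqref{sigmabound} and $z\le Q$, there is $Q_0\in(0,1)$, depending only on $m$, such that $\sigma\le-1$ whenever $Q\le Q_0$. Fix $\beta\in(0,1)$, depending only on $f$ and $m$, so that
\begin{equation}\label{beta}
\beta^2|\nabla f|^2\le Q_0,\qquad \Big(\frac{2m-1}{\beta f}+2m\Big)\beta^2|\nabla f|^2-1<\beta\Delta f .
\end{equation}
In particular $\beta f\le r$. Choose a regular value $L>\max(R/\beta,r_0)$ of $f$. The set $\Omega_1=\{f<L\}$ is relatively compact and contains $B(o,R)$. Its boundary is smooth, and may be empty.

For $0<\rho<\min(r_0,R)$ and $\rho<R_1<R$, put
\[
\Omega=\Omega_1\setminus\overline B(o,\rho),\qquad u_-=\rho+\beta(f-\rho),\qquad q_*=\sqrt{Q_*},\qquad \hat t=\min(t,R_1).
\]

\begin{lemma}\label{existence}
If $R_1$ is close enough to $R$, then for all sufficiently small $\eps>0$ there is a function $u$, belonging to $W^{3,p}(\Omega)$ for all $p<\infty$, such that
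\begin{enumerate}
\item $u=\rho$ on $\partial B(o,\rho)$, $u>R$ on $\partial\Omega_1$, and $\beta f\le u_-\le u\le q_*r$;
\item $|\nabla u|\le q_*$;
\item $\Delta u=H(u)Q+\sigma(\hat u,z)/\ell(\hat u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $t\ge\rho$ and $Q\le Q_*$, let $G(t,Q)=H(t)Q+\sigma(\hat t,z)/\ell(\hat t)$. For $Q\ge Q_*$, let $G(t,Q)=h(t)Q$, where $h(t)=G(t,Q_*)/Q_*$. Then $G$ is locally Lipschitz and $|G|\le K(1+Q)$ for some constant $K$.

\emph{A Riccati inequality.} By \eqref{sigma}, $h\to h_0=H+k$ in the Lipschitz norm on $[\rho,\infty)$ as $\eps\to0$, where $k(t)=1/(2\ell(\hat t))\ge\frac12$. For $t<R_1$, \eqref{logder} and \eqref{simplex} give
\[
k'+2Ck=\frac{2-\gamma-2\theta x_2}{2\ell^2}\ge\frac{1+x_3}{2x_3}\ge1 .
\]
For $t>R_1$ we have $k'+2Ck=2Ck\ge1$. Since $H'+\frac{H^2}{2m-1}=\kappa-\frac{2m-2}{2m-1}T^2$, it follows that $h_0'+\frac{h_0^2}{2m-1}\ge\kappa+\frac1{2m-1}$. For small $\eps$, therefore,
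\begin{equation}\label{riccati}
h'+\frac{h^2}{2m-1}\ge\kappa\qquad\text{almost everywhere on }[\rho,\infty).
\end{equation}
The Riemannian Laplacian comparison theorem gives $\Delta r\le h_1(r)$ in the barrier sense, where $h_1(t)=(2m-1)\mu\coth\mu t$ and $\mu^2=\kappa/(2m-1)$. This function satisfies $h_1'+\frac{h_1^2}{2m-1}=\kappa$, and $h_1-H\to0$ as $t\to0$. Hence $h_1<h_0$ on $(0,\infty)$.

\emph{Barriers.} Since $H(t)\le\frac{2m-1}t+2m$ and $\ell\le1$, \eqref{beta} gives
\[
\Delta u_->G(u_-,|\nabla u_-|^2).
\]
Let $L'>R$ be the value of $u_-$ on $\partial\Omega_1$, and let $d$ be the distance to $\partial\Omega_1$. Put
\[
u_+=\min\{\rho+q_*(r-\rho),\ L'+q_*d\},
\]
omitting the second entry if $\partial\Omega_1$ is empty. As $u_-$ is $1$-Lipschitz, $u_-\le u_+$ on $\Omega$, with equality on $\partial\Omega$.

The Laplacian comparison theorem, applied to the centers of exterior tangent balls, gives $\Delta d\le\Lambda$ on $\Omega_1$ in the barrier sense, where $\Lambda$ depends only on $\Omega_1$. Take $R_1$ so close to $R$ that $k(R_1)>\Lambda$. Recall that $h_1<h_0$ and that $\overline\Omega$ is compact. So for small $\eps$, the function $u_+$ has at each point of $\Omega$ a smooth upper support function with gradient of length $q_*$ and Laplacian less than $Q_*h(u_+)=G(u_+,Q_*)$.

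\emph{Existence.} Let $\Pi u=\max(u_-,\min(u,u_+))$. For $0\le\varsigma\le1$ consider
\[
\Delta u-u=\varsigma\big[G(\Pi u,|\nabla u|^2)-\Pi u\big]\ \text{ in }\Omega,\qquad u=\varsigma u_-\ \text{ on }\partial\Omega .
\]
The maximum principle bounds $\sup|u|$. For solutions of $|\Delta u|\le K(1+|\nabla u|^2)$ with smooth Dirichlet data, $\sup|\nabla u|$ is bounded in terms of $K$, $\sup|u|$, the data and the domain \cite[Chapter 4]{lu}. Linear estimates and the Leray--Schauder theorem \cite[Theorem 11.3]{gt} now give a solution $u\in C^2(\overline\Omega)$ for $\varsigma=1$. Its Laplacian is Lipschitz, so $u\in W^{3,p}(\Omega)$ for all $p<\infty$.

At a positive maximum of $u-u_+$ we would have $|\nabla u|=q_*$ and $\Delta u<G(u_+,Q_*)$, whereas the equation gives $\Delta u>G(u_+,Q_*)$. So $u\le u_+$, and likewise $u\ge u_-$. This proves (1) and shows that $\Delta u=G(u,Q)$.

\emph{Gradient bound.} The barriers give $Q\le Q_*$ on $\partial\Omega$. On the open set $\{Q>Q_*\}$ we have $\Delta u=hQ$ and $|\Hess u|^2\ge(hQ-c_1)^2/(2m-1)$. The Bochner formula yields, almost everywhere on this set,
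\[
\frac12\Delta Q-\frac{2m-2}{2m-1}\,h\,\langle\nabla Q,\nabla u\rangle\ge\Big(h'+\frac{h^2}{2m-1}\Big)Q^2-\kappa Q .
\]
The right side is positive by \eqref{riccati}. By the strong maximum principle \cite[Theorem 9.6]{gt}, the set is empty. This proves (2), and (3) follows.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:vol}

Integrating the Bochner formula gives the standard estimate
\begin{equation}\label{hessian}
\int\psi^2|\Hess u|^2\le K_m\int\Big(\psi^2(\Delta u)^2+(\psi^2+|\nabla\psi|^2)|\nabla u|^2\Big)
\end{equation}
for compactly supported Lipschitz $\psi$. We use it to integrate Lemma \ref{divergence}. The weight $\Theta$ below is needed only in Section \ref{sec:ent}.

\begin{lemma}\label{integral}
Let $0<R_0<R$ and $\iota>0$. Let $\Theta$ be a positive Lipschitz function on $[0,R]$ that equals $1$ near $0$ and is constant on $[R_0,R]$. Then there is a function $u$ as in Lemma \ref{existence}, with $\rho,\eps<\iota$ and $R_1>R_0$, such that
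\[
\int_{\{u\le R_0\}}\Theta\Big(1+\frac{E\tau^3}{30A}\Big)\le V(R)+\iota+\int_{\{u\le R_0\}}\frac{\Theta'\langle Y,\nabla u\rangle}{A}.
\]
\end{lemma}

\begin{proof}
For small $\eta>0$ let $R_1=R-(R-R_0)e^{-1/\eta}$. Define $\chi(t)=1$ for $t\le R_0$, $\chi(t)=0$ for $t\ge R_1$, and
\[
\chi(t)=1+\eta\log\frac{R-t}{R-R_0}\qquad\text{for }R_0\le t\le R_1 .
\]
Take $\rho<R_0/2$ so small that $\Theta(\rho)=1$, and apply the divergence theorem to $\chi\Theta Y/A$ on $\Omega$. By Lemmas \ref{divergence} and \ref{sign}, and since $a/\ell^2=E/(2\ell)\ge E/2$,
\begin{equation}\label{stokes}
\int_\Omega\chi\Theta\Big(1+\frac{E\tau^3}{30A}\Big)\le\int_{\partial B(o,\rho)}\frac{\langle Y,\nabla r\rangle}{A(\rho)}+\int_\Omega\frac{(\chi\Theta)'\langle Y,\nabla u\rangle}A+o(1).
\end{equation}
Here $o(1)\to0$ as $\eps\to0$ with $\rho$ and $\eta$ fixed.

We first estimate the term containing $\chi'$. In this paragraph $K$ is independent of $\rho,\eta,\eps$. Let $\psi(t)$ be a fixed Lipschitz function that vanishes for $t\le R_0/2$ and equals $\max(R-t,0)$ for $t\ge R_0$. Since $\sigma$ is bounded and $\ell\sim R-t$, we have $|\psi(u)\Delta u|\le K$. So \eqref{hessian} gives $\int\psi(u)^2|\Hess u|^2\le K$. On $\{R_0\le u\le R_1\}$,
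\[
|\langle Y,\nabla u\rangle|\le K\big((R-u)^2|\Hess u|+R-u\big),\qquad |\chi'|=\frac{\eta}{R-u}.
\]
Hence the term containing $\chi'$ is at most $K\eta$.

Next we estimate the boundary term. On $\partial B(o,\rho)$ we have $\nabla u=q\nabla r$ with $\beta\le q\le q_*$. In tangential directions $\Hess u=q\Hess r$, and $\Hess r=\rho^{-1}g+O(\rho)$. Thus
\[
s-c_1=q(1-q)H+O(\rho),\qquad c_2=q(1-q)(C+T)+O(\rho),
\]
and
\[
\langle Y,\nabla r\rangle=q\Big[\big(azH-bw(C+T)\big)q(1-q)+Ey\Big]+O(\rho)E .
\]
By \eqref{simplex}, $0\le azH-bw(C+T)\le(2m-1)Ez$. If $q\ge1$, the square bracket is therefore at most $E$. If $q<1$, then \eqref{Qbounds} and $z(1-z^\eps)\le\eps$ give
\[
zq(1-q)\le\tfrac12z(1-Q)\le\tfrac16\alpha\tau^3+\eps .
\]
Since $(2m-1)\alpha/6\le\frac15$ and $y\le1-\tau^2/4$, the square bracket is at most $(1+2m\eps)E$. The sphere has area $(1+O(\rho^2))A(\rho)$. So the boundary term in \eqref{stokes} is at most $(1+O(\rho)+O(\eps))V(R)$, with constants depending only on $M$ and $o$.

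The lemma follows by choosing first $\rho$, then $\eta$, and then $\eps$ sufficiently small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Lemma \ref{integral} with $\Theta=1$ along sequences $\iota\to0$ and $R_0\uparrow R$, and call the resulting functions $u_i$. Since $u_i\le q_*r$, the set $\{u_i\le R_0\}$ contains $B(o,R_0/q_*)\setminus\overline B(o,\rho)$. Hence
\begin{equation}\label{deficit}
\vol B(o,R)+\limsup_{i\to\infty}\int_{\{u_i\le R_0\}}\frac{E(u_i)\tau_i^3}{30A(u_i)}\le V(R).
\end{equation}
This proves the inequality.

Suppose that $\vol B(o,R)=V(R)$. A subsequence of $u_i$ converges locally uniformly on $\Omega_1\setminus\{o\}$ to a function $u$ with $\beta f\le u\le r$. On compact subsets of $U=\{u<R\}$ the Laplacians $\Delta u_i$ are bounded, so there the convergence holds in $C^1$ and weakly in $W^{2,p}$. By \eqref{deficit}, $\tau_i\to0$ in $L^3_{\rm loc}(U)$. We have $1-\tau\le Q\le Q_*$, and $\sigma\ge-K(\tau+\eps)$ by \eqref{sigmabound}. Therefore
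\[
|\nabla u|=1,\qquad \Delta u\ge H(u)\qquad\text{on }U .
\]
Through each $x\in U$ there is thus an integral curve of $\nabla u$ along which $u$ runs over $(0,R)$ at unit speed. It issues from $o$, because $\beta f\le u$. Hence $r(x)\le u(x)$. It follows that $u=r$ on $U=B(o,R)\setminus\{o\}$, and that these curves are minimizing geodesics. In particular $B(o,R)$ contains no cut point of $o$.

The inequality $\Delta r\ge H(r)$ says that the ratio of the volume density to that of the model is nondecreasing along radial geodesics. Since the volumes agree, $\Delta r=H(r)$. So for $u=r$ we have $Q=1$ and $s=c_1=0$. By Lemma \ref{basic} and \eqref{ode}, the field $Y_0=aX_1-bX_2+E\nabla r$ satisfies
\[
\cD Y_0+A=-a|\Sigma|^2-b\langle\Sigma,J^*\Sigma\rangle-(a-b)\big(\kappa+\Ric(\nabla r,\nabla r)\big)\le-\tfrac23a|\Sigma|^2 .
\]
The flux of $Y_0/A$ through $\partial B(o,t)$ tends to $V(R)$ as $t\to0$. It tends to $0$ as $t\uparrow R$, because there $\Hess r$ is bounded above and has bounded trace, so that $\Sigma$ is bounded. Integrating over $B(o,R)$ gives $\Sigma=0$.

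Consequently the normal Jacobi fields vanishing at $o$ are, in a parallel frame, those of $\CH^m$. They have the factor $\sinh r\cosh r$ in the direction $J\nabla r$, and $\sinh r$ in the directions orthogonal to it. A unitary identification of tangent spaces therefore induces, through the exponential maps, an isometry of $B(o,R)$ onto the model ball. It is holomorphic because the two complex structures are parallel and agree at $o$. The converse is clear.
\end{proof}

\section{Proof of Theorem \ref{entropy}}\label{sec:ent}

The bound $\Ent(M)\le2m$ follows from Theorem \ref{main}, and $\CH^m$ attains it. For rigidity we use Munteanu's theorem \cite[Theorem 1]{munteanu-rigid}: if $M$ is the universal cover of a compact K\"ahler manifold with $\Ric\ge-2(m+1)g$ and $\lambda_{1,2}(M)=m^2$, then $M$ is isometric to $\CH^m$. By \eqref{brooks} we have $\lambda_{1,2}(M)\le m^2$. So it suffices to show, for a noncompact cover $M$ of this kind, that $\lambda_{1,2}(M)<m^2$ implies $\Ent(M)<2m$.

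\begin{proof}[Proof of Theorem \ref{entropy}]
Suppose $\lambda_{1,2}(M)<m^2$. Choose $\varphi\in C_c^\infty(M)$ with $\|\varphi\|_2=1$ and $\|\nabla\varphi\|_2<m$. By cocompactness there is $D\ge1$ such that every ball of radius $D$ contains the support of a translate of $\varphi$ by a deck transformation.

Let $R>20D$, $R_0=R-1$ and $0<\delta\le1$. Let $\Theta(t)=e^{\delta(t-7D)}$ on $[7D,R-7D]$, extended continuously by constants. Take $u$ from Lemma \ref{integral} with $\iota$ small, and put
\[
W=\{7D\le u\le R-7D\}.
\]
Below, $K$ and $K_0$ denote constants independent of $R$, $\delta$ and $\iota$. Since $q_*\le2$, for each $x\in W$ the ball $B(x,3D)$ lies in $\Omega$, and $1\le u\le R-1$ on it.

For $t\ge1$, \eqref{ode} gives $a'\le4a-E$. Hence for $1\le t\le R-1$,
\[
a(t)\ge\int_t^{t+1/2}e^{-4(t'-t)}E(t')\,dt'\ge\frac{V(R)}K .
\]
In this range, therefore, $\ell\ge1/K$ and $E\ge V(R)/K$. Using $H\ge2m$, $Q\ge1-\tau$ and \eqref{sigmabound}, we obtain
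\[
2m-K(\tau+\eps)\le\Delta u\le K\qquad\text{on }B(x,3D),\ x\in W .
\]
Test the lower bound against a translate of $\varphi^2$ supported in $B(x,D)$. This gives
\[
2m-K\eps-K\int\varphi^2\tau\le\int\varphi^2\Delta u\le2q_*\|\nabla\varphi\|_2 .
\]
For small $\eps$, H\"older's inequality then yields $\int_{B(x,D)}\tau^3\ge1/K$.

On the other hand, $|\langle Y,\nabla u\rangle|\le KV(R)(1+|\Hess u|)$ on $B(x,2D)$. By \eqref{hessian}, the integral of $1+|\Hess u|$ over this ball is at most $K$. Thus
\[
\int_{B(x,2D)}\big(V(R)+|\langle Y,\nabla u\rangle|\big)\le K\int_{B(x,D)}E\tau^3 .
\]
The function $\Theta(u)/A(u)$ varies by a bounded factor on $B(x,2D)$. Sum over a maximal $2D$-separated subset of $W$, for which the balls of radius $D$ are disjoint and those of radius $2D$ cover $W$. Together with Lemma \ref{integral}, this gives a constant $K_0\ge1$ such that
\begin{align*}
\int_W\frac\Theta A\big(V(R)+|\langle Y,\nabla u\rangle|\big)
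&\le K_0\int_{\{u\le R_0\}}\frac{\Theta E\tau^3}{30A}\\
&\le2K_0V(R)+K_0\delta\int_W\frac\Theta A|\langle Y,\nabla u\rangle| .
\end{align*}
Choose $\delta=1/K_0$. Then $\int_W\Theta/A\le2K_0$, and so $\vol W\le Ke^{(2m-\delta)R}$.

Finally, $\beta f\le u\le q_*r$. So for small $\iota$,
\[
B(o,R-7D-1)\subset W\cup\{\beta f\le7D\}.
\]
The last set is compact and does not depend on $R$. Letting $R\to\infty$ gives $\Ent(M)\le2m-\delta$.
\end{proof}

\begin{remark}
By scaling, Theorem \ref{main} applies to every negative lower bound for the Ricci curvature. The weights and the function $u$ depend on $R$, so the proof does not show that $\vol B(o,R)/V(R)$ is monotone. It also uses $0<T\le1\le C$, and it does not treat comparison with balls in $\mathbb{CP}^m$ under a positive lower bound.
\end{remark}

\begin{thebibliography}{99}

\bibitem{blacker-seto} C. Blacker and S. Seto, \emph{First eigenvalue of the $p$-Laplacian on K\"ahler manifolds}, Proc. Amer. Math. Soc. \textbf{147} (2019), 2197--2206.

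\bibitem{datar-seshadri} V. Datar and H. Seshadri, \emph{Volume comparison and rigidity for positive holomorphic sectional curvature}, arXiv:2608.15850.

\bibitem{evans} L. C. Evans, \emph{A second order elliptic equation with gradient constraint}, Comm. Partial Differential Equations \textbf{4} (1979), 555--572.

\bibitem{gt} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, Berlin, 1983.

\bibitem{gky} V. Guedj, B. Kolev, and N. Yeganefar, \emph{A Lichnerowicz estimate for the first eigenvalue of convex domains in K\"ahler manifolds}, Anal. PDE \textbf{6} (2013), 1001--1012.

\bibitem{lu} O. A. Ladyzhenskaya and N. N. Ural'tseva, \emph{Linear and quasilinear elliptic equations}, Academic Press, New York, 1968.

\bibitem{ledrappier-wang} F. Ledrappier and X. Wang, \emph{An integral formula for the volume entropy with applications to rigidity}, J. Differential Geom. \textbf{85} (2010), 461--477.

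\bibitem{li-wang} P. Li and J. Wang, \emph{Comparison theorem for K\"ahler manifolds and positivity of spectrum}, J. Differential Geom. \textbf{69} (2005), 43--74.

\bibitem{liu-local} G. Liu, \emph{Local comparison theorems for K\"ahler manifolds}, Pacific J. Math. \textbf{254} (2011), 345--360.

\bibitem{liu-ricci} G. Liu, \emph{K\"ahler manifolds with Ricci curvature lower bound}, Asian J. Math. \textbf{18} (2014), 69--99.

\bibitem{munteanu-sharp} O. Munteanu, \emph{A sharp estimate for the bottom of the spectrum of the Laplacian on K\"ahler manifolds}, J. Differential Geom. \textbf{83} (2009), 163--187.

\bibitem{munteanu-rigid} O. Munteanu, \emph{On a characterization of the complex hyperbolic space}, J. Differential Geom. \textbf{84} (2010), 611--621; arXiv:0802.0307.

\bibitem{munteanu-wang} O. Munteanu and L. Wang, \emph{Gradient estimate for harmonic functions on K\"ahler manifolds}, Trans. Amer. Math. Soc. \textbf{372} (2019); arXiv:1905.02769.

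\bibitem{ni-zheng} L. Ni and F. Zheng, \emph{Comparison and vanishing theorems for K\"ahler manifolds}, Calc. Var. Partial Differential Equations \textbf{57} (2018), Paper No. 151.

\bibitem{schoen-yau} R. Schoen and S.-T. Yau, \emph{Lectures on differential geometry}, International Press, Cambridge, MA, 1994.

\bibitem{zhang} K. Zhang, \emph{On the optimal volume upper bound for K\"ahler manifolds with positive Ricci curvature} (with an appendix by Y. Liu), Int. Math. Res. Not. IMRN (2022), no. 8, 6135--6156.

\end{thebibliography}

\end{document}
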